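\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{nonexample}{Non-Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}

\title{Collapsing Manifolds Fiber over Limits\\ without Proper Extremal Subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Perelman conjectured that spaces collapsing under a lower curvature bound are fiber bundles over their limit whenever the limit has no proper extremal subsets. The main result proves this for Riemannian manifolds, closed or with locally convex boundary, in all dimensions and for every such compact limit.

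The second result, on which the first rests, states that every blow-up of such a sequence is a metric product, one factor of which has the dimension of the limit.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $n$-manifolds $M_j$ with sectional curvature $\geq-1$ converge to a compact space $X$. A basic question about collapsing is when $M_j$ is a fiber bundle over $X$. It is one if $X$ is a closed Riemannian manifold, by Yamaguchi's theorem \cite{Y91}, and if $\dim X=n$, by Perelman's stability theorem \cite{K07}. In general singular fibers occur, as in a Seifert fibration. In the known examples they lie over extremal subsets of $X$ in the sense of \cite{PP}.

Perelman \cite{P97} conjectured that there is no other obstruction: if $X$ has no proper extremal subsets, the collapsing spaces should fiber over $X$. He proved a homotopy version, later refined by Fujioka \cite{Fu2}. Wong \cite{W}, whose paper is our starting point, obtained the conjectured conclusion for manifolds with boundary under two-sided curvature bounds and a bound on the injectivity radius. Work of Yamaguchi \cite{Y96}, Fujioka \cite{Fu1} and Jiang--Yao \cite{JY} gives bundles when $X$ is almost Euclidean at every point, even if the $M_j$ are Alexandrov spaces.

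Those last results lift distance coordinates from $X$ to $M_j$. A space without proper extremal subsets can be very singular, and need not have regular distance coordinates. This paper proves the conjecture for collapsing Riemannian manifolds with no further condition on $X$.

\medskip\noindent\textbf{Methods}\smallskip

We first show that $M_j$ is close to a metric product at every point and every scale. The proof adapts soul theory to singular blow-up limits. It uses flat strips \cite{CG,P94}, the Sharafutdinov retraction \cite{Sh}, and parallel copies of the soul as in \cite{Yim}. Related rigidity theorems are in \cite{GK,RW}. The topological input comes from \cite{P97,K05}.

We then assemble the local product projections into one submersion. The scheme borrows from the intrinsic Reifenberg theorem \cite{CC}, the nested fibrations of \cite{CFG}, and the quantitative stratification of \cite{LN}. All gluing is topological.

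\medskip\noindent\textbf{Assumptions}\smallskip

The $M_j$ are smooth. This is used for general position and to start the gluing at very small scales. Perelman's conjecture also makes sense for singular $M_j$, and that case is not settled here. The bundles obtained are topological.

\medskip\noindent\textbf{Notations and Conventions}\smallskip

Limits are taken along a fixed nonprincipal ultrafilter $\omega$, and ``almost all $j$'' refers to $\omega$. Distances are written $|xy|$, and $d_A$ is the distance from $A$. Base points of factors are called $o$. An \emph{approximation} is a Gromov--Hausdorff approximation. A \emph{segment} is a shortest path. A point is \emph{regular} if its tangent cone is Euclidean. For a cone $K$, $\Sigma(K)$ is its set of unit vectors. A \emph{flow} is a gradient flow.

The Busemann function of a ray $\gamma$ is $\lim_{t\to\infty}(|\cdot\gamma(t)|-t)$. A \emph{$b$-ray} is a ray along which the function $b$ decreases with unit speed, and a \emph{$b$-direction} is its initial direction. In nonnegative curvature, a $1$-Lipschitz function $b$ with a $b$-ray from every point is concave, also on the double. It satisfies $db(v)=-\max\langle u,v\rangle$, where $u$ runs over the $b$-directions.

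Quoted results are labelled (F1)--(F10) and stated in Appendix~\ref{app}.

\section{Bundle Structures and Metric Structure of Blow-ups}

\subsection{Statement of Theorems}

Throughout, $X$ is a compact Alexandrov space of curvature $\geq-1$ and dimension $k\geq1$ with no proper extremal subsets. The letters $M$, $M_j$ denote compact connected Riemannian $n$-manifolds with sectional curvature $\geq-1$ whose boundary is empty or locally convex.

\begin{theorem}\label{main}
For every $\eta>0$ there is $\mu=\mu(X,n,\eta)>0$ such that every $\mu$-approximation $M\to X$ is $\eta$-close to a locally trivial fiber bundle $M\to X$. The fiber is a compact topological $(n-k)$-manifold, closed if $M$ is closed.
\end{theorem}

Rescale so that $\operatorname{diam}X\geq10$. A \emph{blow-up} is a pointed limit $(Y,y)$ of $(M_j/r_j,x_j)$, where $M_j\to X$ and $0<r_j\leq1$. A \emph{far function} on $Y$ is a limit of functions $(|q_j\,\cdot|-|q_jx_j|)/r_j$ with $|q_jx_j|\geq1$.

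\begin{theorem}\label{split}
Every blow-up is isometric to a product $Z\times W$ in which $\dim Z=k$ and all far functions depend only on the $Z$-coordinate.
\end{theorem}

The almost convex boundaries considered in \cite{W} are also covered.

\begin{corollary}\label{cor}
Let compact $n$-manifolds with sectional curvature $\geq-1$ and second fundamental form $-\tau_j\leq II\leq\lambda$, where $\tau_j\to0$, converge to $X$. Then for large $j$ they are fiber bundles over $X$.
\end{corollary}

\subsubsection{Examples}

\begin{example}
A closed polyhedral surface with cone angles in $(\pi,2\pi]$ has no proper extremal subsets. At a vertex of angle at most $3\pi/2$ there are no three pairwise obtuse directions, so the usual distance coordinates are unavailable.
\end{example}

\begin{nonexample}
The flat manifolds $(T^2\times S^1_\varepsilon)/\mathbb Z_2$, with $\mathbb Z_2$ acting by $-1$ on $T^2$ and by a half turn on the circle, collapse to a sphere with four cone angles $\pi$. Being aspherical, they do not fiber over $S^2$.
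\end{nonexample}

\begin{example}
Round the edge of a thin convex lens in $\R^3$ except at one point, and take the double (compare \cite{LN}). This space has no proper extremal subsets, but one of its tangent cones has an extremal line. So the hypothesis on $X$ does not pass to the factors $Z$.
\end{example}

\subsection{Outline of the Proofs}

For Theorem~\ref{split} we blow up at the largest scale where the product structure fails. The limit $Y$ contains a soul-like convex set $C$. A $k$-disc in $X$ lifts to $M_j$, and we carry it down to this scale, where its boundary links $C$ once. This forces $C$ to have codimension $k$, no boundary outside $\partial Y$, and trivial holonomy on suitable normal rays. Then $Y$ is filled by parallel copies of $C$ and splits.

For Theorem~\ref{main} we cover $M$ by balls that project approximately onto spaces $Z\times\R^m$. We begin with tiny balls, where $m=n-k$, and pass to larger ones while $m$ drops to $0$. The transition maps are made into submersions that commute exactly. Each map depends on boundedly many others, so errors do not accumulate.

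Manifolds are closed until \S\ref{bdry}.

\subsection{Proof of Theorem~\ref{split}}

If $k=1$, then $X$ is a circle and the assertion follows from the splitting theorem. So we assume $k\geq2$ from Lemma~\ref{gp} to the end of this subsection.

\subsubsection{Split pairs and spanning chains}

Call a splitting $Y=Z\times W$ of a blow-up \emph{admissible} if $\dim Z\leq k$ and the far functions depend only on $Z$. We call $W$ the \emph{vertical} factor.

\begin{lemma}\label{unique}
For an admissible splitting, $\dim Z=k$, and a segment lies in a slice $\{z\}\times W$ if and only if all far functions are constant on it. In particular the splitting is unique.
\end{lemma}

\begin{proof}
Fix $x\in Y$, a limit of points $x_j'$. For $q\in X$ at distance more than $2$ from $\lim x_j$, take a limit of segments from $x_j'$ to lifts of $q$. A far function decreases along it with unit speed, so it is tangent to $Z$. These $q$ form a set of positive volume. By angle comparison, the set $\Theta$ of initial directions has positive $(k-1)$-dimensional outer measure. Hence $\dim Z=k$.

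If the far functions are constant on a segment through $x$, its $Z$-component is orthogonal to $\Theta$. A metric sphere in a space of directions has measure zero, so this component vanishes.
\end{proof}

The proof uses only points $q_j$ with $|q_jx_j|>2$. So the splitting does not depend on the base point of $Y$. If $\lim r_j>0$, then $W$ is a point.

\begin{definition}
A pair $(x,r)\in M\times(0,1]$ is \emph{$(m,\delta)$-split} if $d_{GH}(M,X)<\delta$ and there is a continuous pointed $\delta r$-approximation $\alpha$ from $B(x,r/\delta)$ to the corresponding ball in $Z\times\R^m\times W$ such that
\[
\big||qx'|-|qx''|\big|\leq|\alpha_Z(x')\,\alpha_Z(x'')|+\delta r
\]
for $x',x''\in B(x,r/\delta)$ and $|qx|\geq1$. Here $Z$ and $W$ have curvature $\geq-1$, $\dim Z=k$ and $\dim W\leq n$. For $m=0$ we say \emph{$\delta$-split}.

The pair is \emph{$\delta$-spanned} if, for some such $\alpha$ with $m=0$, there is an integral $k$-chain $\sigma$ in $B(x,r)$ such that $\alpha_Z(\partial\sigma)$ avoids $B(o,r/2)$ and $\alpha_Z(\sigma)$ has degree $\pm1$ at the regular points of that ball.
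\end{definition}

A limit of $\delta_j$-split pairs with $\delta_j\to0$ has an admissible splitting. By Lemma~\ref{unique} the factors $Z$ converge without collapse, so (F1) applies to them. Conversely, if a blow-up has an admissible splitting, then for each $\delta$ almost all $(x_j,r_j)$ are $\delta$-split. Thus Theorem~\ref{split} is equivalent to:
\begin{equation}\label{all}
\text{for each $\delta>0$, all pairs in $M$ are $\delta$-split if $M$ is close enough to $X$.}
\end{equation}

In the next lemma chains in $M_j$ are located by their images under continuous approximations $\alpha_j$ to $Y$. ``Away from'' means at a positive distance independent of $j$.

\begin{lemma}[General position]\label{gp}
Let $Y$ be a blow-up of dimension $d$, let $P\subset Y$ be closed and $V\subset Y$ open. Let $\sigma_j$ be $k$-chains lying in a fixed compact subset of $V$, with boundaries away from $P$.
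\begin{itemize}
\item[(a)] If $P$ has covering dimension less than $d-k$, then for almost all $j$ one can add a boundary in $V$ to $\sigma_j$ so that it is away from $P$.
\item[(b)] Let $P$ be convex of dimension $d-k$, and let $\mathcal U$ be a family of open sets covering a dense subset of $P$. Then $\sigma_j$ can likewise be turned into a sum of a chain away from $P$ and a fixed number of chains, each lying in a member of $\mathcal U$ with boundary away from $P$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $V$ is bounded and $P$ is compact. Choose $V'\Subset V$ containing the given compact set, and put $P'=P\setminus V'$. Consider the presheaves
\[
\mathcal H^q(U)=\textstyle\prod_\omega H^q(\alpha_j^{-1}U),
\]
where the product is an ultraproduct and the coefficients are the orientation system of $M_j$. By (F8) their stalks vanish for $q>n-d$.

Ultraproducts are exact, so there is a Mayer--Vietoris spectral sequence for each finite open cover. The direct limit over covers of $(P,P')$ gives
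\[
\check H^p(P,P';\mathcal H^q)\ \Longrightarrow\ \varinjlim\textstyle\prod_\omega H^{p+q}(\alpha_j^{-1}A,\alpha_j^{-1}A'),
\]
where $(A,A')$ runs over neighborhoods of $(P,P')$. The left side vanishes if $p>\dim P$ or $q>n-d$. So the right side vanishes in degree $n-k$.

For compact neighborhoods with preimages $(A_j,A_j')$, duality gives
\[
\check H^{n-k}(A_j,A_j')=H_k(M_j\setminus A_j',M_j\setminus A_j).
\]
Hence the class of $\sigma_j$ in this group vanishes for a small fixed pair $(A,A')$ and almost all $j$. We may take $A\setminus V'\subset\operatorname{int}A'$, and then excision places the homology in $V'$.

(b) Take a maximal disjoint family of open balls of $P$, each with closure in a member of $\mathcal U$. Its complement in $P$ is closed and nowhere dense, so has smaller dimension. Apply (a) to this complement. The new chains come near $P$ only in compact subsets of finitely many of the balls. Now subdivide.
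\end{proof}

\begin{lemma}\label{down}
There are $\delta_*>0$ and $L_*>2$ with the following property. If $\delta\leq\delta_*$, $(x,r)$ is $\delta$-spanned, and $(x,r')$ is $\delta$-split for all $r'\in[r/L_*,r]$, then $(x,r')$ is $\delta$-spanned for some $r'\in[r/L_*,r/2]$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\delta_j\to0$ and $L_j\to\infty$. Their limit is an admissible product $Z\times W$. By (F1) the spanning chains have degree $\pm1$ near $o\in Z$. Choose $\rho<1/4$ so that $d_o$ has no critical points in $B(o,2\rho)\setminus\{o\}\subset Z$. Put $P=\{o\}\times W$.

Suppose $w$ is interior to a segment from $o$ to $a$ in $W$. The flow of $d_{Z\times\{a\}}$ preserves the $Z$-coordinate and carries a neighborhood of $(o,w)$ into $B(y,\rho/4)$. Such $w$ are dense, unless $W$ is a point and no flow is needed.

Apply Lemma~\ref{gp}(b), discard the chain away from $P$, and move the others by lifts of these flows. We get chains in $B(y,\rho/3)$, of degree $\pm1$ near $o$, with boundary away from $P$. Add the trace of their boundary under the lifted flow of $\min(d_P,2\rho/3)$. The result has boundary near $\{d_P=2\rho/3\}$ and lies in $B(y,\rho)$.

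By Lemma~\ref{unique}, the splittings at $(x_j,\rho r_j)$ converge to the same product. By (F1) these pairs are $\delta_j$-spanned, a contradiction.
\end{proof}

\subsubsection{The first scale at which splitting fails}

Suppose that \eqref{all} fails at points $x_j\in M_j$, where $M_j\to X$. For each large $i$ choose $r_j^i$ so that $(x_j,r_j^i)$ is not $(1/i)$-split, while $(x_j,r)$ is for $2r_j^i\leq r\leq1$. Then $r_j^i\to0$ as $j\to\infty$. The blow-up $Y_i$ at this scale is nonnegatively curved and has no admissible splitting. We shall construct one when $i$ is large.

Let $Y_*$ be the limit of the asymptotic cones of the $Y_i$. By a diagonal argument, $Y_*$ is the blow-up at $x_j$ at scales $R_j\to0$, where $R_j/r_j^i\to\infty$ for each $i$ and $(x_j,R_j)$ is $o(1)$-split. Thus $Y_*=Z_*\times W_*$ admissibly. Both factors are cones.

For $\xi\in\Sigma(Y_*)$, segments from $x_j$ to lifts of $\xi$ converge to a ray $\gamma_\xi$ in $Y_i$. Let $b_\xi$ be its Busemann function. The angle at infinity between $\gamma_\xi$ and $\gamma_{\xi'}$ is at least $|\xi\xi'|$. A noncontracting self-map of a compact space is an isometry. So for large $i$ the map $\xi\mapsto\gamma_\xi$ is itself an approximation between $Y_*$ and the asymptotic cone of $Y_i$, and we use it to identify their limit with $Y_*$.

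\begin{lemma}\label{setup}
For each $\tau>0$ and large $i$, the space $Y=Y_i$ has these properties.
\begin{itemize}
\item[(a)] Far functions are nonnegative on $\gamma_\kappa$ for $\kappa\in\Sigma(W_*)$.
\item[(b)] For all large $R$, the ball $B(y,100)\subset Y/R$ has a continuous pointed $\tau$-approximation $(z,w)$ to $Z_*\times W_*$, under which each rescaled $b_\xi$ is $\tau$-close to $-\langle\cdot,\xi\rangle$.
\item[(c)] For arbitrarily large $R$ and almost all $j$, there is a $k$-chain in $M_j$ whose image $\sigma$ in $Y/R$ lies in $\{|z|\leq6,\ |w|\leq\frac1{10}\}$, has boundary in $\{|z|\geq5\}$, and has degree $\pm1$ over $B(o,5)\subset Z_*$.
\end{itemize}
\end{lemma}

\begin{proof}
On the segment defining $\gamma_\kappa$, the semiconcave function $d_{q_j}$ has end values differing by $o(R_j)$. This gives (a). Part (b) holds because Busemann functions blow down to those of the asymptotic cone.

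By (F9), $(x_j,r)$ is $(1/i)$-spanned for a small fixed $r$ and almost all $j$. By Lemma~\ref{down}, spanned radii then occur, with ratios at most $L_*$, down to $2L_*r_j^i$. So there are arbitrarily large $R$ for which $(x_j,(R+o(1))r_j^i)$ is spanned.

Along any diagonal sequence these splittings converge to an admissible splitting $Z'\times W'$ of $Y_*$. We claim that it is $Z_*\times W_*$. As in (a), the far functions of the diagonal sequence are nonnegative on $W_*$. So the set $\Theta\subset Z'$ from Lemma~\ref{unique}, taken at the vertex, has no $W_*$-component. Thus $\Theta\subset Z'\cap Z_*$. The $Z'$-component of a vector in $W_*$ is then orthogonal to $\Theta$, hence zero. This gives $W_*\subset W'$, and the reverse inclusion is symmetric.

By (F1) the spanning chains have degree $\pm1$ in $Z_*$. Lifts of the flows that dilate $Z_*$ and contract $W_*$ give them the shape required in (c).
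\end{proof}

Fix $\tau$, small in terms of $Y_*$ only, and fix $Y$. Put $d=\dim Y$. We may assume $m:=d-k\geq1$, since otherwise there is nothing to split. Numerical distances refer to $Y/R$, and $R$ is enlarged whenever necessary. The sign $\approx$ denotes an error tending to $0$ with $\tau$. Put $V_0=\{|z|<7,\ |w|<4\}$.

Let $\cB$ consist of the far functions and the $b_\xi$ with $\xi\in\Sigma(Z_*)$. Every $b_\xi$-ray has the same direction at infinity as $\gamma_\xi$. This has two consequences. First, by concavity, every $b\in\cB$ is nondecreasing on every $b_\kappa$-ray with $\kappa\in\Sigma(W_*)$. Second, at any point a $b_\xi$-direction and a $b_{\xi'}$-direction make an angle at least $|\xi\xi'|$. As in Lemma~\ref{unique}, the latter gives:

\begin{lemma}\label{rich}
Suppose a closed convex subcone $B\subset T_xY$ of dimension at most $k$ contains all $b$-directions, $b\in\cB$. Then $\dim B=k$, and for each nonzero $v\in B$ some $b\in\cB$ has $db(v)\neq0$.\qed
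\end{lemma}

\subsubsection{A convex set of codimension $k$}

Choose a sequence $b_l$ dense in $\cB$ and containing $b_\xi$ for a dense set of $\xi$. The function
\[
G=-\sum_l2^{-l}e^{-b_l}
\]
is concave. It is fixed before any rescaling.

\begin{lemma}\label{vector}
Let $D$ be a nonempty superlevel set of $G$ and $x\notin D$. There is $v\in T_xY$ along which $d_D$ and all $d_a$, $a\in D$, have positive derivative, and all $b_\kappa$, $\kappa\in\Sigma(W_*)$, have nonnegative derivative.
\end{lemma}

\begin{proof}
By (F3) choose $v$ with $\langle v,\cdot\rangle\leq-dG$. The differential $dG$ is positive on directions of segments to $D$ and nonnegative on $b_\kappa$-directions. Apply the first variation formula.
\end{proof}

\begin{lemma}\label{link}
Let $R$ be large as in Lemma~\ref{setup}(c). Let $D=\{G\geq t\}$, where $t\geq G(y)$ and $d_D(y)\leq1$. Then $|z|\approx0$ on $D\cap B(y,100)$, and $\partial\sigma$ does not bound mod $2$ in $V_0\setminus D$.
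\end{lemma}

\begin{proof}
Each $b_l$ is bounded below on $\{G\geq G(y)\}$, and the bound tends to $0$ after rescaling. Using a finite net of directions $\xi$ gives the first claim.

Let $\beta$ be a minimum of finitely many $b_\kappa$, chosen so that
\[
-|w|-\tau\leq\beta\leq-|w|/2+\tau.
\]
Take $\beta=0$ if $W_*$ is a point. Put $u=\min(d_D,\beta+5)$, which is positive on $V_0\setminus D$.

This function has no critical points in $\{0<u\leq4\}$. Indeed, use the vector of Lemma~\ref{vector}. Where $u=\beta+5$ we have $\beta<\beta(y)$, and tilting the vector slightly toward $y$ makes both derivatives positive.

The flow of $\min(u,4)$ preserves $\{u>0\}\cap B(y,50)$. Points of this set with $d_D\leq4$ lie in $B(y,20)$. The other moving points follow the flow of $\beta$, which brings them closer to $y$. So every compact subset is pushed into $\{u\geq4\}$, while $\partial\sigma$ stays fixed.

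On $\{u\geq4\}$ we have $|w|\leq2+2\tau$ and $d_y\geq3$, hence $|z|>2$. A filling of $\partial\sigma$ would therefore give a mod $2$ filling of $z(\partial\sigma)$ in $Z_*\setminus\{o\}$. This is impossible, since $z(\sigma)$ has odd degree.
\end{proof}

It follows that $G$ attains its maximum. Otherwise the distance from $y$ to $\{G\geq t\}$ takes every positive value. When it equals $1$, that set misses $\sigma$, contrary to Lemma~\ref{link}.

Let $C$ be the maximum set of $G$. It is convex. By strict concavity of $-e^{-t}$, every $b\in\cB$ is constant on $C$. We add constants so that they all vanish there. The set $C$ contains the $b_\kappa$-rays from its points. Hence, for large $R$,
\begin{equation}\label{shape}
C\approx\{o\}\times W_*\quad\text{in }B(y,100).
\end{equation}

At a regular point of $C$ the $b$-directions are orthogonal to $C$. So $\dim C\leq m$ by Lemma~\ref{rich}. If $\dim C<m$, Lemma~\ref{gp}(a) moves $\sigma$ off $C$, contrary to Lemma~\ref{link}. Thus $\dim C=m$.

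Let $C_1$ be the set of regular points of $C$ at which $Y$ is locally orientable in the sense of (F5). By (F4), $C_1$ is convex and contains the interior of every geodesic of $C$ whose interior meets it. If nonempty, it has full measure in $C$.

Near a regular point $c\in C$, choose $a_0,\dots,a_m\in C$ with pairwise obtuse comparison angles at $c$. By (F2), the map $(d_{a_1},\dots,d_{a_m})$ identifies a neighborhood of $c$ in $Y$ with $\R^m\times P$. The set $C$ becomes the graph of a continuous map $\R^m\to P$. If $P_c$ is the fiber through $c$, then
\[
H_k(P_c,P_c\setminus c)=H_d(Y,Y\setminus c).
\]
For $c\in C_1$ let $g(c)$ be the boundary of a generator. It is a small $(k-1)$-cycle linking $C$. For nearby $c'\in C_1$, the cycle $g(c')$ is homologous to $\pm g(c)$ near $c$ in the complement of $C$.

On an open dense subset of $C$, the graph lies locally in one stratum of $P$ and can be straightened. These points have small neighborhoods $U$ with $H_k(U,U\setminus C)=H_k(P_c,P_c\setminus c)$. In particular $\pm g$ does not depend on the $a_l$. Apply Lemma~\ref{gp}(b) to these neighborhoods, and join the resulting points by segments in $C_1$. By Lemma~\ref{link}, $C_1\neq\emptyset$, and
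\begin{equation}\label{multiple}
[\partial\sigma]\in\mathbb Z\,[g(c)]\subset H_{k-1}(V_0\setminus C)\qquad\text{for }c\in C_1\cap B(y,1).
\end{equation}
Since $R$ can be arbitrarily large, no $g(c)$ bounds mod $2$ in $Y\setminus C$.

\begin{lemma}
$\partial C\subset\partial Y$.
\end{lemma}

\begin{proof}
Otherwise there is $c_0\in\partial C\setminus\partial Y$ at which the tangent cone of $C$ is a half-space. Then
\[
T_{c_0}Y=\R^{m-1}\times\operatorname{Cone}(\Sigma'),\qquad T_{c_0}C=\R^{m-1}\times\R_+e,
\]
where $\Sigma'$ is $k$-dimensional without boundary. The link of $e$ bounds mod $2$ in $\Sigma'\setminus e$. So for small $\rho$, every $(k-1)$-cycle in $B(e,\rho)\setminus T_{c_0}C$ bounds mod $2$ in $T_{c_0}Y\setminus T_{c_0}C$.

Magnify $Y$ at $c_0$ and take $c\in C_1$ converging to $e$. By (F1), it suffices to move $g(c)$ within $B(c,\rho/2)\setminus C$ to a distance from $C$ independent of the magnification. For then $g(c)$ bounds mod $2$.

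Choose $a_l^\pm\in C$ converging to $e\pm e_l/2$, where $e_1,\dots,e_m$ are orthonormal. For $\theta\ll\rho$ put
\[
h=2\theta+\min_{l,\pm}\big(d_{a_l^\pm}-|a_l^\pm c|\big).
\]
By Lemma~\ref{vector}, $\min(d_C,h)$ has no critical points off $C$. Flow $g(c)$ until this function reaches $\theta$. Points of $B(c,\rho)$ with $d_C\leq\theta$ and $h>0$ are within $O(\theta)$ of $c$. Elsewhere a moving point follows the flow of $h$, with $0<h<\theta$. There at most one point of each pair $a_l^\pm$ realizes the minimum. So $|\nabla h|$ is bounded below, and the distance travelled is $O(\theta)$. The cycle therefore stays in $B(c,\rho/2)$.
\end{proof}

If $\partial Y\neq\emptyset$, we now replace $Y$ by its double and pull back $\cB$, $G$, $C$, $z$ and $w$. The new $C$ is the maximum set of $G$, so it is convex. The reflection acts nontrivially on it, since $C_1$ avoids $\partial Y$, and fixes its boundary pointwise. An isometry that fixes a nonempty boundary is the identity. So in all cases \emph{$C$ has no boundary}. We define $C_1$ and $g$ on the double as before.

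\subsubsection{Flat strips and their holonomy}

Let $b\in\cB$, let $[cc']$ be a segment with ends in $C_1$, and let $\gamma$ be a $b$-ray from $c$. It is orthogonal to $C$. The function $|c'\gamma(t)|^2-t^2$ is concave. It is nonnegative because $b$ is $1$-Lipschitz, so it is nondecreasing. By hinge comparison it never exceeds its initial value. Hence it is constant.

By (F6), letting $t\to\infty$, the segment and $\gamma$ span a flat half-strip ruled by $b$-rays. Its segments parallel to the base will be called \emph{lifts}. The $1$-Lipschitz flow $\Phi^b_t$ of $b$ maps the lift at height $t$ onto $[cc']$. So two lifts from one point make at least the angle of their base segments. As $c$ is regular, $[cc']$ has almost opposite segments at $c$. Comparing with their lifts shows that the strip is unique.

Transport across the strip is therefore a bijection between the $b$-rays at $c$ and those at $c'$. It moves each $\gamma(t)$ by $|cc'|$.

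Now choose a regular point $\xi_0\in\Sigma(Z_*)$ and $\xi_1,\dots,\xi_k\in\Sigma(Z_*)$ such that the functions $-\langle\cdot,\xi_l\rangle$ on $Z_*$ have linear, independent differentials at $\xi_0$. This is possible because countably many concave functions are almost everywhere differentiable, and their directions of descent cannot lie in a hyperplane. These functions are coordinates on a small ball $B(8\xi_0,\rho)$. Put
\[
f=(b_{\xi_1},\dots,b_{\xi_k}),\qquad O=\{z\in B(8\xi_0,\rho),\ |w|<20\}.
\]
The radius $\rho$ depends only on $Y_*$ and is chosen before $\tau$.

At $c\in C_1$, the map sending each $b_\xi$-direction to $\xi$ is $1$-Lipschitz. Its domain lies in the $(k-1)$-dimensional space of normal directions. By Eilenberg's inequality, almost every $\xi\in\Sigma(Z_*)$ has only finitely many $b_\xi$-rays at $c$. Fix such a $\xi$ very near $\xi_0$.

The $b_\xi$-rays from $C_1$ then form a finite covering space of $C_1$. Take one component, with $\ell$ sheets. Let $L_t$ be the closure of the set of points $\gamma(t)$ with $\gamma$ in this component. By (F7), a dense set of segments of $C_1$ extend to infinite geodesics. These lift to infinite geodesics in $L_t$, on which each $b\in\cB$ is bounded and concave. Hence every $b\in\cB$ is constant on $L_t$.

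The flow of $G$ does not increase the distance to any point of $C$. It converges to a $1$-Lipschitz retraction $Q:Y\to C$ with $|x\,Qx|\leq2d_C(x)$. A \emph{leaf} is the image of an isometric embedding $\iota:C\to Y$ such that $Q\iota=\mathrm{id}$ and $b\circ\iota$ is constant for all $b\in\cB$.

\begin{lemma}\label{near}
Let $L$ be a leaf or one of the sets $L_t$.
\begin{itemize}
\item[(a)] Let $s\in L$ be nearest to $x\notin L$. Then $[sx]$ is orthogonal to every segment from $s$ that is a limit of segments of infinite geodesics in $L$.
\item[(b)] If $x\in O$, $d_L(x)<\rho$ and $f(x)=f(L)$, then $x\in L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $TL\subset T_sY$ be the limit of the magnifications of $L$ at $s$. Let $B$ be the convex cone of vectors $v$ with $\langle v,\cdot\rangle\leq0$ on $TL$. It contains the direction of $[sx]$ and all $b$-directions. Let $A$ be the cone of initial vectors of the segments in (a).

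Each ray of $A$ extends to a curve $\R\to TL$ that is a limit of infinite geodesics. For $v\in B$, the function $-\langle v,\cdot\rangle$ is concave and nonnegative on this curve, and zero at the vertex. So it vanishes. Thus $A\perp B$, which proves (a).

If $p$ and $p'$ are midpoints of $[av]$ and $[a'v']$, with $a,a'\in A$ and $v,v'\in B$, two applications of triangle comparison give
\[
4|pp'|^2\geq|aa'|^2+|vv'|^2.
\]
By lifting segments of $C$, we see that $A$ contains a noncontracting image of a dense subset of an $m$-dimensional cone. Comparing packing numbers gives $\dim B\leq d-m=k$.

Suppose (b) fails as $\rho\to0$ and $\tau/\rho\to0$. Near $O$ the $b_{\xi_l}$-rays extend backward almost straight. By the strainer estimates of \cite{BGP}, the cones $T_sY$ converge to a product $\R^k\times T'$, and the $b_{\xi_l}$-directions converge to a basis of $\R^k$. Since $f(x)=f(s)$, the direction of $[sx]$ converges to a unit vector in $T'$. The limit of the cones $B$ thus has dimension at least $k+1$, which is impossible.
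\end{proof}

\begin{lemma}
$\ell=1$.
\end{lemma}

\begin{proof}
Take $R$ so large that the covering is connected over $C_1\cap B(y,1)$. Let $\Psi_t$ be the flow of $d_C$, and put $\Omega=\bigcup_tL_t$.

A trajectory of $\Psi$ that meets $L_8$ starts in $\Omega$. To see this, let it meet $L_8$ at $\gamma(8)$, where $\gamma\subset\Omega$ is a ray from $C$. Consider $F=d_C+d_{\gamma(16)}-16\geq0$. Angle comparison gives $1-|\nabla d_C|\leq\mathrm{const}\cdot F$ along the trajectory. Hence $F'\geq-\mathrm{const}\cdot F$. So $F$ vanishes from the start, and the trajectory lies on $\gamma$.

By \eqref{shape}, $L_8\approx\{8\xi\}\times W_*$. Lemma~\ref{near}(b) then gives
\[
L_8\cap O=O\cap f^{-1}(f(L_8)).
\]
For a $(k-1)$-cycle $s$ in $V_0\setminus C$, consider its trace $\Psi_{[0,9]}s$. The trace meets $L_8$ only in $O$, and its boundary misses $L_8$. Let $I(s)$ be the degree of $f$ at the value $f(L_8)$ on the part of the trace in $O$. This defines a homomorphism $I:H_{k-1}(V_0\setminus C)\to\mathbb Z$.

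On $\partial\sigma$ the flow is close to the radial flow of $Z_*$. So $I(\partial\sigma)=\pm1$. By \eqref{multiple}, we can fix the sign of $g(c)$ for every $c\in C_1\cap B(y,1)$ by requiring $I(g(c))=1$.

In a small neighborhood $U$ of $c$, the set $\Omega\setminus C$ consists of $\ell$ disjoint relatively closed sheets. On $U$, the map $I$ factors through $H_{k-1}(U\setminus C,U\setminus\Omega)$, which is a direct sum over the sheets. Hence
\[
1=I(g(c))=I_1(c)+\dots+I_\ell(c),\qquad I_l(c)\in\mathbb Z.
\]
The summands define a locally constant function on the connected covering space. So they are equal, and $\ell$ divides $1$.
\end{proof}

\subsubsection{The product structure}

Since $\ell=1$, our rays define $1$-Lipschitz maps $\iota_t:C\to Y$, with $\iota_0$ the inclusion.

\begin{lemma}
Every point of $Y$ lies on a leaf.
\end{lemma}

\begin{proof}
Let $\iota$ be $\iota_8$ followed by finitely many flows $\Phi_t^b$, $b\in\cB$. We first show that $\iota(C)$ is a leaf. The map $h=Q\iota$ is $1$-Lipschitz and properly homotopic to the identity. By (F5) it is onto. If $C$ is compact, $h$ is therefore an isometry.

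If $C$ is not compact, let $\beta$ be the Busemann function on $Y$ of a ray in $C$. Every $b\in\cB$ is nondecreasing on $\beta$-rays. For a $\beta$-direction $u$ this gives
\[
d\beta(\nabla b)\leq-\langle u,\nabla b\rangle\leq-db(u)\leq0,
\]
and the same holds with $G$ in place of $b$. Hinge comparison with a right angle gives $\beta\circ\iota_8\leq\beta$. So $\beta\circ h\leq\beta$.

The infimum of these $\beta$, over the rays from a fixed point, has compact superlevel sets $S$ exhausting $C$. We have shown that $h(S)\supset S$. A right inverse of $h$ is a noncontracting self-map of $S$, hence an isometry onto $S$. Thus $h$ is an isometry in this case too. It follows that $\iota$ is an isometric embedding. Each $b\circ\iota$ is bounded and concave, hence constant by (F7). So $\iota h^{-1}$ parametrizes a leaf.

Take $x_0\in L_8$ close to $(8\xi,o)$, and consider
\[
(t_1,\dots,t_k)\longmapsto f\big(\Phi^{b_{\xi_1}}_{t_1}\cdots\Phi^{b_{\xi_k}}_{t_k}x_0\big)
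\]
on a small cube $[0,\rho']^k$. It is close to an affine map whose matrix is the invertible Gram matrix of the chosen differentials. So its image contains a ball of size depending only on $Y_*$. By Lemma~\ref{near}(b) there is a ball $O'\subset Z_*$, depending only on $Y_*$, such that all points with $z\in O'$ and $|w|\approx0$ lie on leaves. In a double, apply this to each half.

Given $x\in Y$, enlarge $R$ so that $x$ is close to $y$. Let $\xi'$ be the direction of the center of $O'$. A $b_{\xi'}$-ray from $x$ enters the region just found, so it meets a leaf of the kind constructed. The flow of $b_{\xi'}$ carries that leaf to one through $x$.
\end{proof}

If $Qx$ is regular in $C$, the leaf $L$ through $x$ is unique. Indeed, $T_xY=\R^m\times T^\perp$ with $\R^m=T_xL$ and $\dim T^\perp=k$. Let $\gamma$ be a segment from $x$ in another leaf. By Lemma~\ref{rich} it is tangent to $L$, so $\varrho(t)=d_L(\gamma(t))$ is $o(t)$. At a point $s\in L$ nearest to $\gamma(t)$, Lemma~\ref{near}(a) gives $t^2\leq\varrho^2+|sx|^2$. Angle comparison at $\gamma(t)$ then gives $\varrho'\leq\varrho/t$. Hence $\varrho=0$.

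Fix a regular point $c\in C$ and put $Z=Q^{-1}(c)$. When $Qx$ is regular, let $p(x)\in Z$ be the point on the leaf through $x$. Limits of leaves are leaves, so $p$ is continuous. Its domain contains the regular points of $Y$, because a convex cone without boundary in $\R^d$ is a subspace. We claim
\begin{equation}\label{pyth}
|x_0x_1|^2\geq|px_0\,px_1|^2+|Qx_0\,Qx_1|^2.
\end{equation}

It suffices to treat almost all pairs. By (F4), Bishop--Gromov comparison and Fubini's theorem, we may assume that the segment $\gamma=[x_0x_1]$ consists of regular points, and that all $b_l$ are differentiable at $\gamma(t)$ for almost all $t$. Put $\bar\gamma=p\gamma$. Then $b\circ\bar\gamma=b\circ\gamma$ is $1$-Lipschitz for each $b\in\cB$.

Since $Q$ is $1$-Lipschitz and constant on $\bar\gamma$, every limit direction of $\bar\gamma$ at any time lies in $T^\perp$. By Lemma~\ref{rich}, $\bar\gamma$ has finite upper metric derivative at every time.

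For almost every $t$, some $k$ of the $b_l$ have independent unit gradients at $\gamma(t)$. Flows map leaves to leaves, so the numbers $db_l(\nabla b_{l'})$ are the same at $\gamma(t)$ and at $\bar\gamma(t)$. In particular the gradients at $\bar\gamma(t)$ are unit vectors. They are thus opposite to the $b_l$-directions, and $T^\perp=\R^k$ there, with the same Gram matrix. Hence the speed of $\bar\gamma$ equals the length of the $T^\perp$-component of $\gamma'(t)$.

A $1$-Lipschitz retraction of $\R^d$ onto $\R^m$ is the orthogonal projection. So the speed of $Q\gamma$ is the length of the other component. The curve $(\bar\gamma,Q\gamma)$ thus has finite upper derivative everywhere and speed $1$ almost everywhere. It is therefore $1$-Lipschitz, which proves \eqref{pyth}.

As $c$ was arbitrary, the leaves identify the regular fibers of $Q$ isometrically. Let $x'$ be the point over $Qx_1$ on the leaf of $x_0$. By \eqref{pyth} it is the point of that leaf nearest to $x_1$. Hinge comparison at $x'$ gives the reverse of \eqref{pyth}. Passing to completions, $Y=Z\times C$.

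If $Y$ was doubled, the reflection acts as a product of isometries. It fixes a hypersurface and is nontrivial on $C$, so it is trivial on $Z$. Thus the original $Y$ splits as well. Far functions are constant on leaves, so the splitting is admissible. This contradicts the choice of $Y_i$ and proves Theorem~\ref{split}.\qed

\subsection{Proof of Theorem~\ref{main} for closed manifolds}

Put $N=n-k$ and assume $\eta<1$. For $m=N,N-1,\dots,0$ in turn, we choose constants in the order
\[
A_m,\ C_m,\ H_m,\ \nu_m,\ \theta_m,\ K_m,\ \Lambda_m,\ \delta_m.
\]
Each may depend on those before it, and $\delta_m$ is very small in terms of them. Finally $\mu$ is chosen. By \eqref{all}, we may assume that all pairs in $M$ are $\delta_0$-split.

The factors $Z$ in all blow-ups are topological manifolds. This follows from (F1) by comparing radii $r$ and $r/2$ repeatedly, starting from $X$.

\subsubsection{Vertical lines}

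Let $r_m(x)$ be the supremum of the $r\leq\eta$ such that $(x',s)$ is $(m,\delta_m)$-split whenever $|xx'|<r$ and $s\leq r$. Put $R_m=\max_{l\geq m}r_l$ and $R_{N+1}=0$. These functions are $1$-Lipschitz, and $r_0=\eta$. Since $M$ is smooth, $r_N$ has a positive minimum.

\begin{lemma}\label{persist}
Fix $m\geq1$ and $\delta_m$. If the vertical factor of the blow-up at $(x_j,s_j)$ splits off $\R^m$, then $r_m(x_j)\geq2s_j$ for almost all $j$.
\end{lemma}

\begin{proof}
Consider any blow-up at $(x_j',s_j')$ with $|x_jx_j'|<2s_j$ and $s_j'\leq2s_j$. Segments from $x_j'$ of length about $s_j$ in the $2m$ coordinate directions converge to $m$ orthogonal lines. As in Lemma~\ref{setup}(a), far functions are nonnegative on these lines. Being concave, they are constant there. By Lemma~\ref{unique} the lines are vertical.
\end{proof}

\begin{lemma}\label{few}
There are $A_m$ and $C_m\geq1$ such that the following holds for any $\Lambda_m$, if $\delta_m$ is small. Suppose $(x,s)$ is $(m,\delta_m)$-split. Then the $W$-coordinates of the points of $B(x,\Lambda_ms)$ with $R_{m+1}\leq s$ are covered by fewer than $A_m$ balls of radius $C_ms$.
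\end{lemma}

\begin{proof}
Among sufficiently many points of a nonnegatively curved space of dimension at most $n$, three form a comparison angle close to $\pi$. Indeed, the doubling property yields a long sequence $p_0,p_1,\dots$ among them with $|p_0p_{l+1}|\gg|p_0p_l|$. Two of the directions from $p_0$ are close. The comparison angle at the nearer of the two points is then close to $\pi$.

If the lemma fails, first let $\delta_m\to0$ and apply this to $C_m$-separated points of the limit of $W/s$. Then let $A_m,C_m\to\infty$, taking the middle point of the triple as base point. A diagonal blow-up has $m+1$ vertical lines. This is impossible for $m=N$, and contradicts Lemma~\ref{persist} for $m<N$.
\end{proof}

\subsubsection{Charts}

A \emph{generation} is a pair $(m,s)$, where $s$ is an integer power of $\Lambda_m$. We call $m$ its \emph{level}. A point $x$ is a \emph{candidate} for it if
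\[
R_{m+1}(x)\leq s\qquad\text{and}\qquad r_m(x)\geq\Lambda_ms.
\]
Order the generations by decreasing $m$, then by increasing $s$. Start with a generation of level $N$ for which all points are candidates. Only finitely many later generations have candidates.

For each candidate $x$, fix an $(m,\delta_m)$-splitting of $(x,s)$. Take $K_m=1000C_m/\theta_m$. There is an index $i\in\{1,\dots,A_m\}$, the \emph{type} of $x$, such that with $\rho=K_m^is$,
\begin{equation}\label{isol}
\text{all candidates in $B(x,100\rho)$ have $W$-coordinate within $\theta_m\rho$ of $o$.}
\end{equation}
Indeed, each ball from Lemma~\ref{few} rules out at most one $i$.

Choose a maximal $\rho/2$-separated set among the candidates of each type. Each chosen point is the center $x_a$ of a \emph{chart} $a$. The chart has level $m(a)=m$, radius $\rho_a=\rho$, and an approximate projection $\pi_a$ to $E_a=Z\times\R^m$. Put $D_a=B(o,10\rho_a)\subset E_a$.

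Color the charts of each type so that centers within $20\rho$ have different colors. The number of colors depends only on $n$. Let $H_m$ bound the number of pairs (type, color). Order the charts by generation, type and color. Say that $a<b$ are \emph{near} if $|x_ax_b|\leq20\rho_b$. Take
\[
\Lambda_m=1000\,H_mK_m^{A_m}/\theta_m.
\]

We add the generations one at a time. After adding one, we discard every older chart whose center is a candidate for it. The remaining charts are \emph{present}.

\begin{lemma}\label{comb}
Let $c$ belong to the generation $(m,s)$, and let $a<c$ be present when it is added.
\begin{itemize}
\item[(a)] If $a,c$ are near and differ in generation or type, then $\rho_a\leq\theta_{m(a)}\rho_c$.
\item[(b)] If $|x_ax_c|\leq\Lambda_ms/2$, then $\rho_a\geq s\prod_{l\geq m}\Lambda_l^{-2}$. If also $m(a)=m$, then $a$ belongs to $(m,s)$ or $(m,s/\Lambda_m)$.
\item[(c)] While present, a chart is near later charts of at most two generations of each level.
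\end{itemize}
\end{lemma}

\begin{proof}
(a) For equal levels this is the choice of $K_m$ and $\Lambda_m$. Otherwise put $l=m(a)$. Then $\rho_a\leq K_l^{A_l}r_l(x_a)/\Lambda_l$, and $r_l(x_a)\leq s+20\rho_c$.

(b) We have $r_m(x_a)\geq s$. The point $x_a$ was not a candidate for any generation strictly between its own, say $(m(a),s_a)$, and $(m,s)$. If $m(a)=m$, this gives $s_a\geq s/\Lambda_m$. Otherwise it gives, at $x_a$,
\[
R_{m(a)}\leq\Lambda_{m(a)}^2s_a,\qquad R_l\leq\Lambda_l^2R_{l+1}\ \ (m<l<m(a)),\qquad s\leq\Lambda_mR_{m+1}.
\]

(c) Nearness to a chart of $(m,s)$ gives $R_{m+1}(x_a)\leq\Lambda_ms$. Nearness to one of $(m,s')$ with $s'\geq\Lambda_m^2s$ gives $r_m(x_a)\geq\Lambda_m^2s$. If both held, $a$ would have been discarded at $(m,\Lambda_ms)$.
\end{proof}

By (a), the balls $B(x_a,\rho_a)$ of the present charts always cover $M$. At the end we add a last generation with a single chart $*$. It has level $0$, $E_*=X$ and $\rho_*=\infty$, and $\pi_*$ is the given $\mu$-approximation. Since $R_0=\eta$, the proof of (b) shows that the charts then present have radius at least $\eta\prod\Lambda_l^{-2}$. We take $\mu$ much smaller than this.

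For $z\in D_a$, choose $\hat z\in M$ corresponding to $(z,o)\in E_a\times W$, and put
\[
n_c(z)=|\hat zx_c|/\rho_c.
\]
Suppose $a<b\leq c$ and $n_a,n_b,n_c\leq10$ at $z$. If $z'\in D_b$ is within $\theta_{m(a)}\rho_a$ of $\pi_b(\hat z)$, then
\begin{equation}\label{move}
n_c(z')\leq n_c(z)+20\,\theta_{m(a)}.
\end{equation}
If $b$ and $c$ have the same generation and type, this follows from \eqref{isol}. Otherwise it follows from Lemma~\ref{comb}(a). We arrange that $\theta_0\leq\dots\leq\theta_N$.

\subsubsection{Straight maps}

Let $a<c$ be near and present together. A map $e$ from an open subset of $D_a$ to $E_c$ is \emph{$\varepsilon$-straight} if
\begin{itemize}
\item $e(z)$ is within $\varepsilon\rho_a$ of $\pi_c(\hat z)$ for all $z$, and
\item $e$ is the first component of an open embedding into $E_c\times\R^{m(a)-m(c)}$ that changes distances by at most $\varepsilon\rho_a$.
\end{itemize}

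\begin{lemma}\label{ext}
For each $\varepsilon>0$ there is $\varepsilon'>0$ such that the following hold for $m(a)=m$, if $\delta_m$ is small.
\begin{itemize}
\item[(a)] The ball $B(o,30\rho_a)\subset E_a$ has an $\varepsilon\rho_a$-approximation to a ball in $E_c\times\R^{m-m(c)}$ whose first component, composed with $\pi_a$, is $\varepsilon\rho_a$-close to $\pi_c$ on $B(x_a,20\rho_a)$.
\item[(b)] Let $S\subset\{n_a\leq9\}$. Let $g$ be defined on the $\nu_m\rho_a$-neighborhood of $S$, and be $\varepsilon'$-straight on each ball of that radius centered in $S$. Then $g|_S$ extends to an $\varepsilon$-straight map $D_a\to E_c$.
\end{itemize}
\end{lemma}

\begin{proof}
Take counterexamples with $\delta_m,\varepsilon'\to0$, and blow up at $(x_a,\rho_a)$. By Lemma~\ref{comb}(b) and the order of the constants, the errors of $\pi_a$ and $\pi_c$ are $o(\rho_a)$. By Lemma~\ref{unique}, the two limit splittings have the same vertical factor $\R^m\times W_a=\R^{m(c)}\times W_c$. Since $R_{m+1}(x_a)\leq\rho_a$, Lemma~\ref{persist} shows that $W_a$ has no line. So $\R^{m(c)}$ is a factor of $\R^m$. This proves (a).

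For (b), use (F1) to identify the source and the target with their limits $E\times\R^{m-m(c)}$ and $E$. Cover the Hausdorff limit of the sets $S$ by finitely many balls of radius $\nu_m/2$. On each, $g$ is the first component of an open embedding. Its limit is isometric and commutes with the projection to $E$. After a rigid motion of the Euclidean factor, the embeddings thus converge to the inclusion.

On overlaps these embeddings differ by maps that preserve the $E$-coordinate and converge to the identity. The fiberwise form of (F10) glues them, one at a time, to an embedding near $S$ with first component $g$. The ordinary form of (F10) extends it to the whole ball. The extensions converge to the inclusion, a contradiction.
\end{proof}

By (a), a composition of straight maps through a chart $b$ is straight. Its absolute error is bounded by a constant times the two absolute errors, plus $o(\rho_b)$ as $\delta_{m(b)}\to0$.

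\subsubsection{Making the transitions commute}

For near charts $a<c$ that are present together, we define a number $\lambda(a,c)\in[8,9]$. If some $z\in D_a$ has $n_a(z),n_c(z)\leq\lambda(a,c)$, we also define a $\theta_{m(a)}$-straight map $e_{ca}:D_a\to E_c$. For charts $a<b<c$ present together, these maps will satisfy
\begin{equation}\label{cocycle}
e_{ca}=e_{cb}\circ e_{ba}\quad\text{wherever }n_a,n_b,n_c\leq\lambda(a,c).
\end{equation}

In the first generation $W$ is almost a point. By (F1), $\pi_a$ is close to an open embedding $p_a:B(x_a,100\rho_a)\to E_a$. Put $e_{ca}=p_cp_a^{-1}$ and $\lambda=9$.

A later generation $\cG$ is added in two stages. In both, $\lambda(a,c)$ is the minimum of $9$ and the values of $\lambda$ on the pairs on which $(a,c)$ \emph{depends}, minus $3\nu_{m(a)}$. We take $\theta_m\leq\nu_m/100$.

\emph{Stage 1: $a,c\in\cG$.} Proceed by increasing $c$ and, for fixed $c$, by decreasing $a$. The pair $(a,c)$ depends on $(a,b)$ and $(b,c)$ for all $b$ between them and near both. Prescribe $e_{ca}=e_{cb}e_{ba}$ on
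\[
S_b=\{n_a,n_b,n_c\leq\lambda(a,c)\}.
\]
For $b<b'$ the prescriptions agree where the $\nu_{m(a)}\rho_a$-neighborhoods of $S_b$ and $S_{b'}$ meet. Indeed, by \eqref{move} the earlier cases of \eqref{cocycle} apply there, and give
\[
e_{cb}e_{ba}=e_{cb'}e_{b'b}e_{ba}=e_{cb'}e_{b'a}.
\]
Lemma~\ref{ext}(b), with $S=\bigcup S_b$, provides $e_{ca}$.

\emph{Stage 2: $a$ older than $\cG$.} Proceed by decreasing $a$. All pairs $(a,c)$ with $c\in\cG$ are treated together and get the same $\lambda$. They depend on the near pairs $(a,b)$ and $(b,c)$, where $b>a$ is older than $\cG$ and near $a$, and $c\in\cG$. They also depend on the pairs in $\cG$ whose members are near $a$.

Let $c$ be the first chart of $\cG$ for which $e_{ca}$ is required. Construct $e_{ca}$ as in Stage 1, with $S_b=\{n_a,n_b\leq\lambda\}$. No condition on $n_c$ is needed, since $n_c$ varies by at most $30\theta_{m(a)}$ on $D_a$. For every other required $c'\in\cG$ put $e_{c'a}=e_{c'c}e_{ca}$. On $S_b$,
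\[
e_{c'a}=e_{c'c}e_{cb}e_{ba}=e_{c'b}e_{ba}.
\]
The relations with two charts of $\cG$ follow from Stage 1 and \eqref{move}. So \eqref{cocycle} holds.

It remains to justify the bounds on $\lambda$ and on the errors. Consider a chain of pairs, each depending on the next. Call the first member of a pair its \emph{source}. Along the chain the sources do not decrease, and consecutive distinct sources are near.

The sources of level $m$ come from at most two generations. For let $a$ be the first of them, and let $c$ be the first from a third generation $(m,s)$. Then $a$ is present when $c$ is added, and $|x_ax_c|\leq40H_mK_m^{A_m}s\leq\Lambda_ms/2$. This contradicts Lemma~\ref{comb}(b). Hence there are at most $2H_m$ sources of level $m$.

While the source stays fixed, each step moves the second member to an earlier generation, or to an earlier (type, color) in the generation of the source. By Lemma~\ref{comb}(c), a chain therefore has at most
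\[
h_m=2H_m(H_m+2N+4)
\]
pairs with source of level $m$. This number does not depend on $\delta_m$ or on any constant of lower level. Taking $\nu_m=1/(3(N+1)h_m)$ gives $\lambda\geq8$.

For the errors, iterate Lemma~\ref{ext}(b) and the composition estimate $h_m$ times. This gives $\varepsilon_m>0$ such that all maps with source $a$ of level $m$ are as straight as we wish, provided that $\delta_m$ is small and the maps with lower-level source $b$ used in their construction have absolute error below $\varepsilon_m\rho_a$. By Lemma~\ref{comb}(b), $\rho_b/\rho_a$ is bounded by constants chosen before $\delta_{m(b)}$. So this last requirement is met when $\delta_{m(b)}$ is chosen. This completes the construction.

\subsubsection{Conclusion}

We define topological submersions $p_c:B(x_c,\rho_c)\to E_c$, each within $\rho_c/2$ of $\pi_c$, such that $p_c=e_{ca}p_a$ on overlaps of charts present together. The first generation has them already. For $c$ in a new generation put
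\[
p_c=e_{ca}\circ p_a\quad\text{on }B(x_a,\rho_a)\cap B(x_c,\rho_c),
\]
where $a$ runs over the older present charts. These balls cover $M$. If $z=p_a(x)$, then $|\hat zx|\leq3\rho_a$, so \eqref{cocycle} applies at $z$. Hence $p_c$ is well defined and compatible with the other maps. It is within $4\rho_a$ of $\pi_c$ on $B(x_a,\rho_a)$.

Each $p_c$ is locally a projection with Euclidean fiber, being a composition of such maps. So $p_*:M\to X$ is a proper topological submersion with manifold fibers. It is $\eta$-close to $\pi_*$, because all $\rho_a<\eta/4$. By (F10) it is a fiber bundle.\qed

\subsection{Manifolds with boundary}\label{bdry}

A manifold with locally convex boundary is an Alexandrov space. Only two points of the proof change.

First, Lemma~\ref{gp} used that $M_j$ is closed. By \cite{Ko}, the doubles of the $M_j$ have arbitrarily close smooth metrics with a uniform lower curvature bound. Their blow-up maps onto $Y$, with fibers of at most two points. So the preimages of $Y$ and $P$ have the same dimensions as $Y$ and $P$. Apply Lemma~\ref{gp}(a) in the doubles and fold the chains back. Part (b) follows as before, and with it Theorem~\ref{split}.

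Second, we need $r_N>0$. In the definition of an $(N,\delta)$-split pair, allow a half-space with any base point in place of $\R^N$. In the definition of a straight map with $m(a)=N>m(c)$, likewise allow a half-space in place of the Euclidean factor. The charts of lower level are unchanged. The proof of Lemma~\ref{ext} still applies, since a factor complementary to a Euclidean factor of a half-space is a half-space. The resulting submersion has manifolds with boundary as fibers. This proves Theorem~\ref{main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Following \cite{W}, attach the warped collar $\partial M_j\times_\phi[0,\tau_j]$ with $\phi(t)=1-\tau_jt+t^2/2$. By the Gauss equation its curvature is bounded below uniformly. Its outer boundary is totally geodesic. Along the seam, the sum of the second fundamental forms is nonnegative, so the metric can be smoothed by \cite{Ko}. The new manifolds are homeomorphic to the old ones and converge to $X$. Rescale and apply Theorem~\ref{main}.
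\end{proof}

\appendix
\section{Results Quoted}\label{app}

Basic Alexandrov geometry is taken from \cite{BGP}. We also use the following.

\begin{itemize}
\item[(F1)] \emph{Stability} \cite{K07}. Under pointed convergence without collapse, the approximations are $o(1)$-close on bounded sets to open embeddings.

\item[(F2)] \emph{Regular maps} \cite{P93}. If $a_0,\dots,a_m$ have pairwise obtuse comparison angles at $c$, then near $c$ the map $(d_{a_1},\dots,d_{a_m})$ is topologically a projection $\R^m\times P\to\R^m$. The fiber $P$ is stratified by manifolds and is locally the product of a stratum with a cone.

\item[(F3)] \emph{Gradient flows} \cite{Pet07}. Flows of concave functions are $1$-Lipschitz. Flows of uniformly semiconcave functions converge under Gromov--Hausdorff convergence, and $|\nabla f|$ is lower semicontinuous. At each point $df\leq\langle\nabla f,\cdot\rangle$, and some vector $v$ satisfies $df\leq-\langle v,\cdot\rangle$.

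\item[(F4)] \emph{Regular points} \cite{OS,Pet98}. Tangent cones are isometric along the interior of a segment. The regular points form a convex set of full measure.

\item[(F5)] \emph{Fundamental classes} \cite{GP,HS}. An Alexandrov space without boundary has a locally finite mod $2$ fundamental class. In dimension $d$, the group $H_d(Y,Y\setminus c;\mathbb Z)$ is $\mathbb Z$ or $0$. In the first case we call $Y$ \emph{locally orientable} at $c$, and a generator restricts to generators at nearby points.

\item[(F6)] \emph{Rigidity} \cite{GM}. In nonnegative curvature, a hinge with equality in Toponogov's theorem spans a flat triangle.

\item[(F7)] \emph{Infinite geodesics} \cite[Theorem 1.4]{BMS}. On an Alexandrov space without boundary, almost every direction generates an infinite geodesic, and the geodesic flow preserves the Liouville measure.

\item[(F8)] \emph{Small balls} \cite[Theorem 6.1]{K05}. Let complete $n$-manifolds without boundary, with a uniform lower curvature bound, converge to a $d$-dimensional space $Y$. For $x\in Y$ there are arbitrarily small $r$ such that, for $x_j\to x$ and large $j$, the ball $\overline B(x_j,r)$ has the homotopy type of a complex of dimension at most $n-d$.

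\item[(F9)] \emph{Approximate lifting} \cite{PP,P97}; see also \cite{Fu2}. The space $X$ is a topological manifold. Let Alexandrov spaces of fixed dimension and curvature $\geq-1$ converge to $X$. Any homotopy of a finite complex in $X$ whose initial map lifts with error $o(1)$ lifts with error $o(1)$. In particular maps of discs lift.

\item[(F10)] \emph{Deformations} \cite{EK}, \cite[\S\S5--6]{Si}; see also \cite[\S4]{K07}. Let $U''\Subset U'\Subset U$ be open subsets of a manifold, possibly with boundary. For an open embedding of $U$ close enough to the inclusion, there is another, also close to the inclusion, that agrees with it on $U''$ and with the inclusion outside $U'$. If the first preserves the projection to a factor of a product, so can the second. A proper topological submersion with manifold fibers is a fiber bundle.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{BMS} E. Bru\`e, A. Mondino, D. Semola, \emph{The metric measure boundary of spaces with Ricci curvature bounded below}, Geom. Funct. Anal. 33 (2023); arXiv:2205.10609.
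\bibitem{BGP} Yu. Burago, M. Gromov, G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).
\bibitem{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I}, J. Differential Geom. 46 (1997).
\bibitem{CFG} J. Cheeger, K. Fukaya, M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).
\bibitem{CG} J. Cheeger, D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).
\bibitem{EK} R. Edwards, R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem{Fu1} T. Fujioka, \emph{A fibration theorem for collapsing sequences of Alexandrov spaces}, arXiv:1905.05484.
\bibitem{Fu2} T. Fujioka, \emph{Application of good coverings to collapsing Alexandrov spaces}, arXiv:2010.02520.
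\bibitem{GM} K. Grove, S. Markvorsen, \emph{New extremal problems for the Riemannian recognition program via Alexandrov geometry}, J. Amer. Math. Soc. 8 (1995).
\bibitem{GP} K. Grove, P. Petersen, \emph{A radius sphere theorem}, Invent. Math. 112 (1993).
\bibitem{GK} L. Guijarro, V. Kapovitch, \emph{Restrictions on the geometry at infinity of nonnegatively curved manifolds}, Duke Math. J. 78 (1995).
\bibitem{HS} J. Harvey, C. Searle, \emph{Orientation and symmetries of Alexandrov spaces with applications in positive curvature}, J. Geom. Anal. 27 (2017).
\bibitem{JY} Y. Jiang, X. Yao, \emph{Fiber bundle theorems for collapsing Alexandrov spaces}, arXiv:2612.03920.
\bibitem{K05} V. Kapovitch, \emph{Restrictions on collapsing with a lower sectional curvature bound}, Math. Z. 249 (2005); arXiv:math/0110087.
\bibitem{K07} V. Kapovitch, \emph{Perelman's stability theorem}, Surveys in Differential Geometry XI (2007).
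\bibitem{Ko} N. Kosovskii, \emph{Gluing of Riemannian manifolds of curvature at least $\kappa$}, St. Petersburg Math. J. 14 (2003).
\bibitem{LN} N. Li, A. Naber, \emph{Quantitative estimates on the singular sets of Alexandrov spaces}, Peking Math. J. 3 (2020).
\bibitem{OS} Y. Otsu, T. Shioya, \emph{The Riemannian structure of Alexandrov spaces}, J. Differential Geom. 39 (1994).
\bibitem{P93} G. Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. 5 (1994).
\bibitem{P94} G. Perelman, \emph{Proof of the soul conjecture of Cheeger and Gromoll}, J. Differential Geom. 40 (1994).
\bibitem{P97} G. Perelman, \emph{Collapsing with no proper extremal subsets}, Comparison Geometry, MSRI Publ. 30 (1997).
\bibitem{PP} G. Perelman, A. Petrunin, \emph{Extremal subsets in Aleksandrov spaces and the generalized Liberman theorem}, St. Petersburg Math. J. 5 (1994).
\bibitem{Pet98} A. Petrunin, \emph{Parallel transportation for Alexandrov space with curvature bounded below}, Geom. Funct. Anal. 8 (1998).
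\bibitem{Pet07} A. Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surveys in Differential Geometry XI (2007).
\bibitem{RW} X. Rong, Y. Wang, \emph{Finite quotient of join in Alexandrov geometry}, arXiv:1609.07747.
\bibitem{Sh} V. Sharafutdinov, \emph{The Pogorelov--Klingenberg theorem for manifolds homeomorphic to $\R^n$}, Siberian Math. J. 18 (1977).
\bibitem{Si} L. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972).
\bibitem{W} J. Wong, \emph{Collapsing manifolds with boundary}, arXiv:0711.3483.
\bibitem{Y91} T. Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound}, Ann. of Math. 133 (1991).
\bibitem{Y96} T. Yamaguchi, \emph{A convergence theorem in the geometry of Alexandrov spaces}, S\'emin. Congr. 1, Soc. Math. France (1996).
\bibitem{Yim} J.-W. Yim, \emph{Space of souls in a complete open manifold of nonnegative curvature}, J. Differential Geom. 32 (1990).
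\end{thebibliography}

\end{document}
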